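# A short proof of quantitative central collapse for Lipschitz maps from the Heisenberg group to $L_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, elementary proof of the quantitative central collapse theorem of Cheeger, Kleiner and Naor. It rests on one observation: if a real function on the Heisenberg group oscillates along the center at some scale, then smoothing it at a larger scale lowers its horizontal total variation. This can happen only at few scales. The argument uses no cuts, monotone sets or geometric measure theory, and it gives the optimal rate up to a $\log\log$ factor. A final section, not needed for the main theorem, removes that factor and so reproves the sharp $L_4$ inequality of Naor and Young.

## 1. Introduction

Let $\mathbb H$ be the three-dimensional Heisenberg group, with its Carnot–Carathéodory metric $d$ and its center $\{z_t:t\in\mathbb R\}$. A *vertical pair* is a pair $(y,yz_t)$ with $t\ne0$. Sets of vertical pairs are measured by the Haar measure $dy\,dt$. For a map $f$ into $L_1$, put
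$$Q_f(x_1,x_2)=\frac{\|f(x_1)-f(x_2)\|_{L_1}}{d(x_1,x_2)}.$$

**Theorem 1** (Cheeger–Kleiner–Naor [4, Theorem 1.1]). *There is a universal $\delta\in(0,1)$ with the following property. For every $p\in\mathbb H$, every $1$-Lipschitz $f:B_1(p)\to L_1$ and every $\varepsilon\in(0,\frac14)$, there is $r\in[\varepsilon,\frac14]$ such that, for at least half of the points $x\in B_{1/2}(p)$, at least half of the vertical pairs in $B_r(x)$ satisfy*
$$Q_f(x_1,x_2)\le(\log(1/\varepsilon))^{-\delta}.$$
*The same statement holds if one counts only pairs with $d(x_1,x_2)\in[\frac12\varepsilon r,\frac32\varepsilon r]$.*

The first form is that of the 2009 preprint, and the second is that of the journal version. We prove both.

**Previous work.** Cheeger and Kleiner proved qualitative central collapse twice: using the structure of sets of finite perimeter [2], and by classifying monotone sets [3]. The 83-page paper [4] proves Theorem 1 through a stability theorem for monotone sets, and estimates the exponent as $2^{-60}$. The best known result is the inequality of Naor and Young [8]: every $u\in C_c^\infty(\mathbb H)$ satisfies
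$$\left(\int_0^\infty\Big(\frac1r\int_{\mathbb H}|u(xz_{r^2})-u(x)|\,dx\Big)^4\frac{dr}r\right)^{1/4}\lesssim\int_{\mathbb H}|\nabla u|, \tag{1}$$
where $\nabla$ is the horizontal gradient. They also show that the exponent $4$ cannot be lowered. Their proof combines the corona decompositions of [7] with the foliated corona decompositions developed in the 146-page paper [8].

**What is new.** The statements proved here are known; the contribution is the proofs.

* Sections 2–4 prove Theorem 1 in full. The core is Section 3, which consists of two calculus lemmas and a telescoping sum. It gives the compression bound $C\,\omega(\log(1/\varepsilon))$, where
$$\omega(\Lambda)=\Big(\frac{\log(1+\Lambda)}{\Lambda}\Big)^{1/4}.$$
* Section 5 proves (1) by the same method, which improves $\omega(\Lambda)$ to $\Lambda^{-1/4}$.

No result of [2, 3, 4, 7, 8] is used.

**The idea and its sources.** If averaging the vector field $\nabla u$ over balls barely lowers its $L^1$ norm, then $\nabla u$ has nearly constant direction on a typical ball. So $u$ is nearly invariant in the perpendicular direction. A long thin rectangle aligned with that direction lifts to a path between two points of a vertical pair, and $u$ changes little along this path. Otherwise, smoothing $u$ lowers $\int|\nabla u|$ by a definite amount.

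The loss of norm under averaging is a form of De Giorgi's excess. That a constant horizontal normal forces invariance along the center is the rigidity step of Franchi, Serapioni and Serra Cassano [5]. Pigeonholing a monotone quantity over scales is also the scheme of [4]. The formulation through vertical-versus-horizontal inequalities comes from [1, 6, 7]. The stretching automorphisms of Section 5 also appear in [8].

## 2. Notation

We write $\lesssim$ and $O(\cdot)$ for bounds with universal constants, unless stated otherwise.

Let $\mathbb H=\mathbb R^2\times\mathbb R$, with product
$$(v,t)(v',t')=(v+v',\,t+t'+v\wedge v'),\qquad v\wedge v'=v_1v_2'-v_2v_1'.$$
Write $v$ for $(v,0)$ and $z_t$ for $(0,t)$. Then
$$v\cdot v'=v'\cdot v\cdot z_{2v\wedge v'}. \tag{2}$$
Lebesgue measure is invariant under left and right translations and under inversion.

A curve $(c(s),t(s))$ is *horizontal* if $t'=c\wedge c'$, and its length is the Euclidean length of $c$. The distance $d$ is the least length of a horizontal curve joining two points. It is left invariant. Put $|g|=d(0,g)$ and $B_r=B_r(0)$. The dilation $h_r(v,t)=(rv,r^2t)$ is an automorphism that multiplies distances by $r$, so $\operatorname{vol}B_r=r^4\operatorname{vol}B_1$.

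A horizontal curve starting at $0$ ends at a height equal to twice the signed area between $c$ and its chord. By the planar isoperimetric inequality, $|z_t|=\sqrt{2\pi|t|}\le3\sqrt{|t|}$.

For $u\in C_c^\infty(\mathbb H)$, define $\nabla u(x)\in\mathbb R^2$ by
$$\langle\nabla u(x),\xi\rangle=\partial_\xi u(x)=\tfrac{d}{ds}\big|_{s=0}\,u(x\cdot s\xi).$$
Let $\|\cdot\|$ be the $L^1(\mathbb H)$ norm, using the Euclidean norm for $\mathbb R^2$-valued functions. Put
$$T_gu(x)=u(xg),\qquad P(u)=\|\nabla u\|,\qquad V_u(r)=\frac{\|T_{z_{r^2}}u-u\|}{r}.$$
Integrating $\nabla u$ along the left translates of a geodesic from $0$ to $g$ gives
$$\|T_gu-u\|\le|g|\,P(u). \tag{3}$$

We use two averaging operators:
$$A_\rho=\frac1{\operatorname{vol}B_\rho}\int_{B_\rho}T_g\,dg,\qquad S_\sigma=\frac1{\sigma^2}\int_0^{\sigma^2}T_{z_t}\,dt.$$
Both preserve integrals and do not increase $\|\cdot\|$. Since $z_t$ is central, $S_\sigma$ commutes with $A_\rho$ and with $\nabla$. Finally, put
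$$\Delta_\rho(u)=\|\nabla u\|-\|A_\rho\nabla u\|\ge0.$$

## 3. The scalar estimate

Throughout this section $u\in C_c^\infty(\mathbb H)$ is real valued.

**Lemma 2** (thin rectangles). *For $r>0$ and $q\ge8$,*
$$V_u(r)\le132\,q^{-1}P(u)+4q^3\Delta_{qr}(u).$$

*Proof.* Put $\rho=qr$ and fix $x\in\mathbb H$. Choose a unit vector $\nu$ with $\langle A_\rho\nabla u(x),\nu\rangle=|A_\rho\nabla u(x)|$. Let $\xi\perp\nu$ be the unit vector with $\xi\wedge\nu=1$.

Put $a=qr/8$ and $b=4r/q$. Let $\gamma$ be the horizontal path from $0$ made of four straight steps $a\xi,\ b\nu,\ -a\xi,\ -b\nu$. By (2), it ends at $z_{2ab}=z_{r^2}$. Its length is less than $\rho/2$, so $B_{\rho/2}\,\gamma(s)\subset B_\rho$ for every $s$.

Integrate the derivative of $u$ along $xg\gamma$, and average over $g\in B_{\rho/2}$. Since $\operatorname{vol}B_\rho=16\operatorname{vol}B_{\rho/2}$, we get
$$A_{\rho/2}|T_{z_{r^2}}u-u|(x)\le32a\,A_\rho|\partial_\xi u|(x)+32b\,A_\rho|\nabla u|(x).$$
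At every point of $\mathbb H$,
$$(\partial_\xi u)^2=|\nabla u|^2-(\partial_\nu u)^2\le2|\nabla u|\,(|\nabla u|-\partial_\nu u).$$
Hence, by the inequality of arithmetic and geometric means,
$$|\partial_\xi u|\le q^{-2}|\nabla u|+q^2(|\nabla u|-\partial_\nu u).$$
Substituting this and using the choice of $\nu$ gives
$$\frac1rA_{\rho/2}|T_{z_{r^2}}u-u|(x)\le\frac{132}{q}A_\rho|\nabla u|(x)+4q^3\Big(A_\rho|\nabla u|(x)-|A_\rho\nabla u(x)|\Big).$$
This inequality no longer involves $\nu$ or $\xi$. Integrate it over $x$. ∎

The field $A_\rho\nabla u$ need not be a horizontal gradient. After a further average along the center, it nearly is one.

**Lemma 3** (smoothing). *Let $0<\rho\le\sigma$ and $u'=A_\rho S_\sigma u$. Then $u'\in C_c^\infty(\mathbb H)$, and*
$$\|u'-u\|\le4\sigma P(u),\qquad P(u')\le P(u)-\Delta_\rho(u)+\frac{6\rho}{\sigma}P(u).$$

*Proof.* The function $u'$ is an average of translates $T_gu$ with $|g|\le4\sigma$. So it lies in $C_c^\infty(\mathbb H)$, and the first bound follows from (3).

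Let $\psi=S_\sigma u$, and let $Z$ denote differentiation in the central coordinate. Then $Z\psi=\sigma^{-2}(T_{z_{\sigma^2}}u-u)$. For $g=(v,t)$, relation (2) gives
$$\partial_\xi(T_g\psi)=T_g\big(\partial_\xi\psi+2(\xi\wedge v)Z\psi\big).$$
Average this over $g\in B_\rho$, where $|v|\le\rho$. We obtain the pointwise bound
$$|\nabla u'-S_\sigma A_\rho\nabla u|\le\frac{2\rho}{\sigma^2}\,A_\rho|T_{z_{\sigma^2}}u-u|. \tag{4}$$
By (3), the right side has integral at most $6(\rho/\sigma)P(u)$. Also $\|S_\sigma A_\rho\nabla u\|\le\|A_\rho\nabla u\|=P(u)-\Delta_\rho(u)$. ∎

**Proposition 4.** *For all $a>0$ and $\Lambda\ge1$,*
$$\frac1\Lambda\int_a^{e^\Lambda a}V_u(r)\,\frac{dr}r\lesssim\omega(\Lambda)\,P(u).$$

*Proof.* Fix an integer $q\ge8$ and a number $r_0>0$. Define
$$r_k=q^{6k}r_0,\qquad u_0=u,\qquad u_{k+1}=A_{qr_k}S_{q^5r_k}u_k.$$
Write $P_k=P(u_k)$ and $\Delta_k=\Delta_{qr_k}(u_k)$. By Lemma 3,
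$$P_{k+1}\le(1+6q^{-4})P_k-\Delta_k.$$
So $P_k\le e^6P_0$ for $k\le q^4$, and telescoping gives
$$\sum_{0\le k<q^4}\Delta_k\lesssim P_0.$$
For these $k$, Lemma 3 also gives $\|u-u_k\|\le\sum_{j<k}4q^5r_jP_j\lesssim q^{-1}r_kP_0$. Therefore, by Lemma 2,
$$V_u(r_k)\le V_{u_k}(r_k)+\frac{2\|u-u_k\|}{r_k}\lesssim q^{-1}P_0+q^3\Delta_k.$$
Summing over $k$,
$$\sum_{0\le k<q^4}V_u(q^{6k}r_0)\lesssim q^3P(u).$$
Integrate this over $r_0\in[a,q^6a]$ against $dr_0/r_0$:
$$\int_a^{q^{6q^4}a}V_u(r)\frac{dr}r\lesssim q^3(\log q)\,P(u).$$
Take the least integer $q\ge8$ with $6q^4\log q\ge\Lambda$. Then $q^4\log q\lesssim\Lambda$ and $\log q\lesssim\log(1+\Lambda)$. Hence $q^3\log q\lesssim\Lambda\,\omega(\Lambda)$. ∎

## 4. Proof of Theorem 1

We may assume $p=0$ and $f(0)=0$. Put $\Lambda=\log(1/\varepsilon)>1$.

### 4.1. From real functions to maps into $L_1$

Multiply $f$ by a Lipschitz cutoff to get an $O(1)$-Lipschitz map $F:\mathbb H\to L_1$ that equals $f$ on $B_{3/4}$ and vanishes outside $B_{7/8}$. Put
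$$V_F(r)=\frac1r\int_{\mathbb H}\|F(xz_{r^2})-F(x)\|_{L_1}\,dx.$$
We claim that, for every $a>0$,
$$\frac1\Lambda\int_a^{e^\Lambda a}V_F(r)\frac{dr}r\lesssim\omega(\Lambda). \tag{5}$$

Suppose first that $F=(u_1,\dots,u_m)$ is a smooth $O(1)$-Lipschitz map into $\ell_1^m$, supported in $B_1$. Then $V_F=\sum_iV_{u_i}$. Also $\sum_i|\partial_\xi u_i|\le\operatorname{Lip}F$ for each of the two coordinate vectors $\xi$, so $\sum_iP(u_i)\lesssim1$. Summing Proposition 4 over $i$ gives (5).

The general case follows by approximation. Approximate the compact set $F(\mathbb H)$ by finitely many simple functions, built on disjoint sets $E_1,\dots,E_m$. The linear contraction $\phi\mapsto(\int_{E_i}\phi)_{i\le m}$ from $L_1$ to $\ell_1^m$ then preserves distances in $F(\mathbb H)$ up to an arbitrarily small additive error. So we may assume that $F$ maps into $\ell_1^m$. Now replace $F(x)$ by $\int\chi(g)F(gx)\,dg$, where $\chi$ is a smooth probability density supported near $0$. These maps are smooth and converge uniformly to $F$. By left invariance, their Lipschitz constants are at most $\operatorname{Lip}F$. This proves (5).

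### 4.2. Choosing the scale

Let $\mu$ be the normalized measure on the vertical pairs in $B_1$. For the second form of the theorem, use only pairs at distance in $[\frac12\varepsilon,\frac32\varepsilon]$. In both cases, the map $y\mapsto x\,h_r(y)$ carries $\mu$ to the normalized measure on the pairs counted in $B_r(x)$.

For $r\le\frac14$, let $m(r)$ be the mean of $Q_f(x\,h_r(y_1),x\,h_r(y_2))$, where $x$ is uniform in $B_{1/2}$ and $(y_1,y_2)=(y,yz_t)$ is independent of $x$ with law $\mu$. Both arguments of $Q_f$ lie in $B_{3/4}$. By right invariance of Lebesgue measure,
$$m(r)\lesssim\int V_F\big(r\sqrt{|t|}\big)\,d\mu.$$
Applying (5) with $a=\varepsilon\sqrt{|t|}$ gives
$$\int_\varepsilon^{1/4}m(r)\frac{dr}r\lesssim\Lambda\,\omega(\Lambda).$$

If $\varepsilon\le\frac1{16}$, then $\int_\varepsilon^{1/4}dr/r\ge\Lambda/2$. So some $r\in[\varepsilon,\frac14]$ satisfies $m(r)\le C\omega(\Lambda)$, with $C$ universal. Apply Markov's inequality twice. For at least half of the points $x\in B_{1/2}$, at least half of the counted pairs in $B_r(x)$ satisfy
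$$Q_f\le4C\,\omega(\Lambda).$$
The right side is at most $\Lambda^{-1/5}$ once $\varepsilon\le\varepsilon_0$, for a universal $\varepsilon_0\in(0,\frac1{16}]$. This proves Theorem 1 for $\varepsilon\le\varepsilon_0$, with any $\delta\le\frac15$.

### 4.3. The range $\varepsilon_0<\varepsilon<\frac14$

Up to a constant factor, the theorem is trivial in this range. Since it is stated with constant exactly $1$, we need a slight improvement on the bound $Q_f\le1$. That is the only purpose of the next lemma.

**Lemma 5.** *For every $\theta>0$ there is $c\in(0,1)$ such that, for every $1$-Lipschitz $f:B_1\to L_1$, the vertical pairs in $B_{3/4}$ with $Q_f>1-c$ have measure less than $\theta$.*

*Proof.* Otherwise there are maps $f_j$ with $Q_{f_j}>1-1/j$ on sets of measure at least $\theta$. By Arzelà–Ascoli, we may assume that $\|f_j(x)-f_j(y)\|_{L_1}$ converges on $B_{3/4}\times B_{3/4}$ to a pseudometric $D\le d$. Then $D=d$ on the limit superior of those sets, which has measure at least $\theta$. By symmetry, for some $t_0>0$ the set
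$$\Omega=\{(x,t):\ t\ge t_0,\ \ x,xz_t\in B_{3/4},\ \ D(x,xz_t)=|z_t|\}$$
has positive measure. In the rest of this proof, constants may depend on $t_0$.

The square root of the $L_1$ metric embeds isometrically in Hilbert space, and by Schoenberg's criterion [9] this property passes to pointwise limits. So $D(x,y)=|\Phi(x)-\Phi(y)|^2$ for a map $\Phi$ into Hilbert space. Expanding the square gives
$$\begin{aligned}|\Phi(a)+\Phi(b)-\Phi(a')-\Phi(b')|^2={}&D(a,a')+D(b,b')+D(a,b')+D(a',b)\\&-D(a,b)-D(a',b').\end{aligned} \tag{6}$$

We also need the following bound, for $t\ge t_0$ and small $v\in\mathbb R^2$:
$$|(v,t)|\le|z_t|-|v|+O(|v|^3). \tag{7}$$
To see it, join $0$ to $v$ by a major circular arc that encloses signed area $t/2$ with its chord. The horizontal lift of this arc ends at $(v,t)$. The full disc has area $t/2+O(|v|^3)$, so its circumference is $|z_t|+O(|v|^3)$. The omitted minor arc has length at least $|v|$, and (7) follows.

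Let $s>0$ be small and put $\tau=2s^2$. Let $g_0=0,g_1,g_2,g_3,g_4=z_\tau$ be the vertices of the horizontal lift of a square of side $s$. Translations are continuous on $L^1(\mathbb H\times\mathbb R)$. So for every small enough $s$ there is $(x,t)$ such that the seven points
$$(xg_i,t)\quad(0\le i\le4),\qquad(x,t+\tau),\qquad(xz_\tau,t-\tau)$$
all lie in $\Omega$. Put $M_i=\Phi(xg_i)+\Phi(xg_iz_t)$. By (6), (7) and $D\le d$,
$$|M_i-M_{i-1}|^2\le2s+2\big(|z_t|-s+O(s^3)\big)-2|z_t|=O(s^3).$$
Hence $|M_4-M_0|^2=O(s^3)$.

On the other hand, the triangle inequality gives $D(x,xz_\tau)\ge|z_{t+\tau}|-|z_t|$. So (6) yields
$$|M_4-M_0|^2\ge\big(|z_{t+\tau}|-|z_t|\big)+\big(|z_{t+\tau}|+|z_{t-\tau}|-2|z_t|\big).$$
Since $t_0\le t\le1$, the first bracket is $\gtrsim s^2$ and the second is $O(s^4)$. This is a contradiction for small $s$. ∎

Now let $\varepsilon\in(\varepsilon_0,\frac14)$ and take $r=\frac14$. In either form of the theorem, the pairs counted in $B_r(x)$ have measure at least $2\theta$, for some $\theta>0$ depending only on $\varepsilon_0$. By Lemma 5, for every $x\in B_{1/2}$ at least half of them satisfy $Q_f\le1-c$. Choose $\delta\in(0,\frac15]$ with $(\log(1/\varepsilon_0))^{-\delta}\ge1-c$. Then $1-c\le\Lambda^{-\delta}$ throughout this range.

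**This completes the proof of Theorem 1.** ∎

## 5. The sharp inequality

This section is not needed for Theorem 1. We prove (1). By Hölder's inequality, (1) allows $\omega(\Lambda)$ to be replaced by $\Lambda^{-1/4}$ in Proposition 4 and in §§4.1–4.2.

The logarithmic loss in Section 3 came from the gaps between the scales $r_k$. We remove it by an induction on the number of scales, in which only one short gap is discarded at each step.

Call a function $w:\mathbb H\to(0,\infty)$ *$R$-slow* if $w(xg)\le e^{|g|/R}w(x)$ for all $x,g$. Define $P_w(u)$ and $V_{u,w}(r)$ as before, with $w\,dx$ in place of $dx$. The proof of (3) gives
$$\|w\,(T_gu-u)\|\le e^{|g|/R}|g|\,P_w(u). \tag{8}$$
For a unit vector $\nu\in\mathbb R^2$, put
$$E_{w,\nu}(u)=\int(|\nabla u|-\partial_\nu u)\,w\ \ge0.$$

Let $K_N\in[1,\infty]$ be the least constant such that
$$\Sigma:=\sum_{j=1}^Na_jV_{u,w}(r_j)\le K_N\big(\alpha P_w(u)+E_{w,\nu}(u)\big),\qquad r_j=2^{-j}r_0, \tag{9}$$
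holds for all $u\in C_c^\infty(\mathbb H)$, all unit $\nu$ and all $r_0>0$, whenever

* $0<\alpha\le1$, $a_j\ge0$ and $\sum_ja_j^{4/3}\le\alpha$;
* $w$ is $R$-slow with $R\ge2^{\sqrt N}\alpha^{-1/4}r_0$.

Define $K_N'$ in the same way, but allowing only $\alpha\ge1/N$. By (8), $\Sigma\lesssim NP_w(u)$, so $K_N'\lesssim N^2$. We will show that $\sup_NK_N<\infty$.

**Lemma 6** (stretching). $K_N\le(1+1/N)K_N'$.

*Proof.* Suppose $\alpha<\beta:=1/N$, and put $\lambda=(\beta/\alpha)^{1/4}>1$. Let $\xi\perp\nu$ be a unit vector. Let $\varphi$ be the automorphism of $\mathbb H$ that fixes the center and acts linearly on $\mathbb R^2$ by $\xi\mapsto\lambda\xi$ and $\nu\mapsto\nu/\lambda$. It preserves measure and is $\lambda$-Lipschitz. So $w\circ\varphi$ is $(R/\lambda)$-slow, and $V_{u\circ\varphi,w\circ\varphi}=V_{u,w}$.

We may therefore apply (9), with constant $K'_N$, to $u\circ\varphi$, the weight $w\circ\varphi$, the coefficients $\lambda^3a_j$ and the parameter $\beta$. Write $X=\partial_\xi u$ and $Y=\partial_\nu u$. After a change of variables, we get
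$$\lambda^4\Sigma\le K_N'\int\Big((1+\beta)\big(\sqrt{\lambda^4X^2+Y^2}-Y\big)+\beta Y\Big)w.$$
The function $s\mapsto\sqrt{sX^2+Y^2}-Y$ is concave and nonnegative on $[0,\infty)$. So its value at $\lambda^4$ is at most $\lambda^4(|\nabla u|-Y)$. Also $\beta Y\le\lambda^4\alpha|\nabla u|$. Divide by $\lambda^4$. ∎

**Lemma 7** (splitting). *For large $N$ and $M=\lfloor2N/3\rfloor$, we have $K_N'\le(1+O(N^{-1/2}))K_M$.*

*Proof.* Take data as in (9), with $\alpha\ge1/N$. Put
$$G=w\nabla u,\qquad P=P_w(u)=\|G\|,\qquad\ell=\lceil\sqrt N\rceil,\qquad\tau=2^{-\ell}.$$
By the pigeonhole principle, there is an integer $k$ with $N/3\le k\le2N/3-4\ell$ such that the indices $k<j\le k+4\ell$ contribute $O(N^{-1/2})\Sigma$ to $\Sigma$.

Let $\Sigma'$ be the part of $\Sigma$ with $j\le k$, and let $\Sigma''$ be the part with $j>k+4\ell$. Each has at most $M$ terms, and we pad each to length $M$ with zero coefficients. Put
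$$\alpha'=\max\Big\{N^{-2},\sum_{j\le k}a_j^{4/3}\Big\},\qquad\alpha''=\max\Big\{N^{-2},\sum_{j>k+4\ell}a_j^{4/3}\Big\}.$$
Then $\alpha',\alpha''\le1$ and $\alpha'+\alpha''\le\alpha+2N^{-2}$. Inside the gap, choose the three scales
$$\sigma=r_{k+\ell},\qquad\rho=r_{k+2\ell},\qquad s=r_{k+3\ell}.$$
We take $N$ so large that $2^{\sqrt N-1}\ge2^{\sqrt M}N^{1/2}$. This guarantees the slowness condition in both applications of (9) below.

*Fine scales.* Let $\kappa$ be the probability density on $\mathbb H$ proportional to $e^{-|g|/s}$. For $x\in\mathbb H$, the weight $w_x(y)=w(y)\kappa(x^{-1}y)$ is $(s/2)$-slow, and $\int w_x\,dx=w$. Put
$$\bar G(x)=\int w_x\nabla u=\int G(xg)\kappa(g)\,dg.$$
Apply (9) to the scales below $r_{k+4\ell}$, with parameter $\alpha''$, weight $w_x$, and a unit vector whose inner product with $\bar G(x)$ is $|\bar G(x)|$. Integrating over $x$ gives
$$\Sigma''\le K_M\big(\alpha''P+\|G\|-\|\bar G\|\big).$$
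Since $B_\rho\,g\supset B_{\rho-|g|}$, we have $\operatorname{vol}(B_\rho g\,\triangle\,B_\rho)\le8(|g|/\rho)\operatorname{vol}B_\rho$. Also $\int|g|\kappa(g)\,dg\lesssim s=\tau\rho$. Hence $\|A_\rho\bar G-A_\rho G\|\lesssim\tau P$, and so $\|A_\rho G\|\le\|\bar G\|+O(\tau)P$. Thus
$$\Sigma''\le K_M\big(\alpha''P+\|G\|-\|A_\rho G\|+O(\tau)P\big). \tag{10}$$

*Coarse scales.* Let $u'=A_\rho S_\sigma u$. Over distances at most $4\sigma$, the weight $w$ changes by a factor $1+O(\tau)$. So (8) and the pointwise bound (4) give
$$\|w\,(u'-u)\|\lesssim\sigma P,\qquad\|w\nabla u'-S_\sigma A_\rho G\|\lesssim\tau P.$$
Since $a_j\le1$ and $\sum_{j\le k}\sigma/r_j\le2\tau$, the first bound shows that replacing $u$ by $u'$ changes $\Sigma'$ by $O(\tau)P$. The second bound gives
$$P_w(u')\le\|A_\rho G\|+O(\tau)P,\qquad\int w\,\partial_\nu u'=\int\langle G,\nu\rangle+O(\tau)P.$$
Now apply (9) to $u'$ on the scales $r_1,\dots,r_k$, with parameter $\alpha'$, weight $w$ and direction $\nu$. We obtain
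$$\Sigma'\le K_M\Big(\alpha'P+\|A_\rho G\|-\int\langle G,\nu\rangle+O(\tau)P\Big). \tag{11}$$

Add (10) and (11). The terms $\|A_\rho G\|$ cancel, and $\|G\|-\int\langle G,\nu\rangle=E_{w,\nu}(u)$. Therefore
$$\big(1-O(N^{-1/2})\big)\Sigma\le K_M\Big(\big(\alpha+O(N^{-2})\big)P+E_{w,\nu}(u)\Big).$$
Since $\alpha\ge1/N$, the lemma follows. ∎

*Proof of (1).* By Lemma 6, every $K_N$ is finite. By Lemmas 6 and 7, $K_N\le(1+O(N^{-1/2}))K_{\lfloor2N/3\rfloor}$ for large $N$. When this is iterated, the errors are dominated by a geometric series. So $K=\sup_NK_N$ is finite.

Take $w\equiv1$ and $\alpha=1$ in (9), and use $E_{w,\nu}(u)\le2P(u)$. Duality between $\ell_{4/3}$ and $\ell_4$ gives
$$\sum_{j=1}^NV_u(2^{-j}r_0)^4\le(3KP(u))^4$$
for all $N$ and $r_0$. Hence $\sum_{j\in\mathbb Z}V_u(2^jr)^4\le(3KP(u))^4$ for every $r>0$. Integrating over $r\in[1,2]$ against $dr/r$ gives (1). ∎
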